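\documentclass[11pt,leqno,oneside,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{claim}[Theorem]{Claim}
\newtheorem{conjecture}[Theorem]{Conjecture}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cF{{\mathcal F}}

\begin{document}

\title{A surface theorem for $PD(3)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an orientable $PD(3)$ group which contains a hyperbolic surface group whose conjugates intersect in finitely generated subgroups and in finitely many patterns. We prove that $G$ either splits over a surface group or is the fundamental group of a closed hyperbolic $3$-manifold. No curvature, coherence or residual hypothesis is made on $G$. This gives an algebraic characterisation of closed hyperbolic $3$-manifold groups. We also show that left-orderable $PD(3)$ groups are almost coherent.
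\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is a {\it $PD(3)$ group} if it is of type $FP$ and $H^i(G;\Z G)$ is infinite cyclic for $i=3$ and zero otherwise. It is {\it orientable} if it acts trivially on $H^3(G;\Z G)$. Such a group is torsion-free and one-ended. The only known examples come from topology.

\begin{conjecture}[Wall]\label{conj:wall}
Every $PD(3)$ group is the fundamental group of a closed aspherical $3$-manifold.
\end{conjecture}

A word hyperbolic $PD(3)$ group has boundary $S^2$ \cite{BM}, so the recent proof of Cannon's conjecture \cite{OAI} settles Conjecture \ref{conj:wall} for these groups. What is missing is a way to obtain negative curvature from algebra. Kapovich and Kleiner obtain it for atoroidal $PD(3)$ groups which are already known to be CAT(0) \cite{KK2}. For a general $PD(3)$ group, even the Tits alternative is open. Boileau and Boyer \cite{BB} proved it when the group is {\it almost coherent}, meaning that its finitely generated subgroups are of type $FP_2$, and is not virtually a torsion-free Tarski monster.

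The arguments of \cite{BB} proceed by finding a {\it surface group}, that is, the fundamental group of a closed aspherical surface, inside $G$. It is natural to ask how much a surface subgroup really says about $G$. In genus one the answer is the torus theorem \cite{DS}, \cite{Bow}: an orientable $PD(3)$ group containing $\Z^2$ either splits over a surface group or is the group of a Seifert manifold. In higher genus, Kropholler and Roller \cite{KR} obtain a splitting when the surface is not crossed by its translates. Our goal is to treat surfaces which do cross their translates.

Let $\cF=(F_1,\dots,F_k)$, $k\geq1$, be a family of surface subgroups of $G$ of negative Euler characteristic. Let $\Delta(\cF)$ be the graph with vertex set $\bigsqcup_i G/F_i$ in which two distinct vertices are adjacent when their stabilisers intersect non-trivially. We say that $\cF$ has {\it finite intersection type} if
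\begin{itemize}
\item the intersection of any two vertex stabilisers is finitely generated;
\item there are finitely many $G$-orbits of complete subgraphs in $\Delta(\cF)$.
\end{itemize}
Both conditions refer only to the subgroups of $G$ and to conjugation.

A coset $gF_i$ separates the Cayley graph of $G$ coarsely into two sides (see \S\ref{sec:walls}). We say that $\cF$ {\it cuts} a subgroup $S$ if, for some such coset, $S$ contains points arbitrarily far from it on both sides. Our main result is the following.

\begin{Theorem}\label{th:main}
Let $G$ be an orientable $PD(3)$ group containing a family $\cF$ of finite intersection type. Then either

$(1)$ $G$ is the fundamental group of a closed hyperbolic $3$-manifold, or

$(2)$ $G$ splits over a surface group which is not cut by $\cF$.
\end{Theorem}

We do not assume that $G$ is finitely presented or almost coherent, nor that it has a proper subgroup of finite index. Together with Agol's theorem \cite{Ag}, Theorem \ref{th:main} gives a virtual Haken theorem.

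\begin{cor}\label{cor:haken}
An orientable $PD(3)$ group containing a surface subgroup of finite intersection type virtually splits over a surface group. \qed
\end{cor}

The surfaces of Kahn and Markovic \cite{KM} show that the hypothesis of Theorem \ref{th:main} holds for all closed hyperbolic manifolds. The absence of an intrinsic algebraic description of $3$-manifold groups is pointed out in \cite{BB}. We obtain one in the hyperbolic case and in the non-Haken case.

\begin{cor}\label{cor:char}
Let $G$ be an orientable $PD(3)$ group.

$(1)$ $G$ is the fundamental group of a closed hyperbolic $3$-manifold if and only if it contains a family of finite intersection type which cuts every surface subgroup.

$(2)$ Suppose that $G$ does not split over a surface group. Then $G$ is a $3$-manifold group if and only if it contains either $\Z^2$ or a surface subgroup of finite intersection type.
\end{cor}

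The closest earlier results are the criteria of Markovic \cite{Mk} and Ha\"issinsky \cite{Ha}, which recognise Kleinian groups from their quasiconvex codimension one subgroups. There $G$ is assumed to be word hyperbolic, whereas here hyperbolicity is the main thing to be proved.

A subgroup is {\it Morse} if each quasi-geodesic with endpoints in it stays within a distance of it which depends only on the quasi-geodesic constants.

\begin{cor}\label{cor:morse}
An orientable $PD(3)$ group containing a Morse surface subgroup of negative Euler characteristic either splits over a surface group or is the fundamental group of a closed hyperbolic $3$-manifold.
\end{cor}

To prove Theorem \ref{th:main} we let $G$ act on Sageev's cube complex \cite{Sa} dual to $\cF$. The vertex stabilisers play the role of the complementary regions of an immersed surface. They inherit finiteness properties from $G$, and this replaces coherence. If one of them is not free, it has a peripheral surface over which $G$ splits. If all of them are free, a parity argument shows that the cube complex contains no large flat squares, although it need not be locally finite. Martin's combination theorem then shows that $G$ is hyperbolic.

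Our second result concerns the supply of surface subgroups. By \cite{KK1}, a subgroup of type $FP_2$ and infinite index in a $PD(3)$ group is free or contains a surface group. This is the reason for the coherence hypothesis in \cite{BB}, where the authors ask to remove it.

\begin{Theorem}\label{th:coherent}
A finitely generated left-orderable subgroup of a $PD(3)$ group is of type $FP_2$. In particular, left-orderable $PD(3)$ groups are almost coherent.
\end{Theorem}

Hence the results of \cite{BB} apply to every left-orderable $PD(3)$ group.

These theorems fall short of Conjecture \ref{conj:wall} and of the full Tits alternative. We do not show that a $PD(3)$ group contains a surface group. We do not treat surface subgroups of infinite intersection type, and we do not identify the vertex groups of the splitting in Theorem \ref{th:main}(2).

The paper is organised as follows. Section \ref{sec:walls} collects the separation properties of surface subgroups. In Section \ref{sec:hyp} we prove a hyperbolicity criterion for groups acting on cube complexes. Theorem \ref{th:main} and its corollaries are proved in Section \ref{sec:main}, and Theorem \ref{th:coherent} in Section \ref{sec:coherence}.

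\section{Walls in $PD(3)$ groups}\label{sec:walls}

In this section $G$ is an orientable $PD(3)$ group, acting on the left on a fixed locally finite Cayley graph. For $A\subset G$ we write $A^c$ for its complement and $N_r(A)$ for its closed $r$-neighbourhood. The set of endpoints of the edges joining $A$ to $A^c$ is denoted $\partial A$. We write
$$A\prec B \quad\text{if}\quad A\subset N_r(B) \text{ for some } r.$$
This relation is transitive. If $H$ is a subgroup, $A\prec H$ means that $A$ lies in finitely many $H$-orbits, and we then call $A$ {\it $H$-finite}. A component of $G\setminus N_r(H)$ is {\it deep} if it is not $H$-finite. The components fall into finitely many $H$-orbits, so the union of those which are not deep is $H$-finite.

We use the following results of Kapovich and Kleiner. The first is also a consequence of \cite{KR}.

\begin{prop}[\cite{KK1}]\label{prop:KK}
$(1)$ If $S\leq G$ is a surface group, then $G\setminus N_r(S)$ has exactly two deep components for all large $r$.

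$(2)$ Let $H\leq G$ be one-ended, of type $FP_2$ and of infinite index. Then there is an $H$-invariant, $H$-finite set containing $H$ whose complement has a deep component with stabiliser in $H$ a surface group.
\end{prop}

A {\it half-space} over a surface group $S$ is an $S$-invariant set $A\subset G$ such that $\partial A$ is $S$-finite while $A$ and $A^c$ are not. The pair $\{A,A^c\}$ is a {\it wall}. By Proposition \ref{prop:KK}(1), each surface subgroup has a subgroup of index at most $2$ which admits a half-space, and the resulting wall is unique up to finite Hausdorff distance. Its two half-spaces are the sides mentioned in the introduction. The stabiliser of a wall contains $S$ with finite index. It is torsion-free, so it is again a surface group.

A set $B$ {\it crosses} $A$ if none of the four sets $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is $S$-finite.

\begin{lemma}\label{lem:side}
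Let $A$ be a half-space over $S$ and let $B\subset G$ satisfy $\partial B\prec A^c$. Then $B$ does not cross $A$, and either $A\prec B$ or $A\prec B^c$.
\end{lemma}

\begin{proof}
For large $r$, each component of $G\setminus N_r(S)$ lies in $A$ or in $A^c$, and exactly one deep component $A'$ lies in $A$. It is $S$-invariant and $A\setminus A'$ is $S$-finite, so $A\prec A'$. The distance from $A'$ to $A^c$ tends to infinity with $r$, so we may assume that $A'$ misses $\partial B$. Being connected, $A'$ is then contained in $B$ or in $B^c$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:oneend}
Let $A$ be a half-space over $S$ and let $H\leq G$ be finitely generated and one-ended. If $S\cap gHg^{-1}=\{1\}$, then $gH\prec A$ or $gH\prec A^c$.
\end{lemma}

\begin{proof}
The coset $gH$ meets each $S$-orbit at most once, so it meets each neighbourhood of $\partial A$ in a finite set. Hence $\{h\in H: gh\in A\}$ has finite boundary in a Cayley graph of $H$, and is finite or cofinite.
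\end{proof}

\begin{lemma}\label{lem:peripheral}
Let $H\leq G$ be one-ended, of type $FP_2$ and of infinite index. Then there are a surface group $S\leq H$ and a half-space $U$ over $S$ with $H\subset U^c$.
\end{lemma}

\begin{proof}
If $H$ is a surface group, take for $U$ a deep component of $G\setminus N_r(H)$ with $r$ large. Otherwise let $U$ be given by Proposition \ref{prop:KK}(2) and let $S$ be its stabiliser in $H$. The edges leaving $U$ lie in finitely many $H$-orbits, and two of them in the same $H$-orbit are in the same $S$-orbit. Thus $\partial U$ is $S$-finite. The set $U$ is deep, and $U^c$ is not $S$-finite because it contains $H$, in which $S$ has infinite index.
\end{proof}

Finally we recall two results on almost invariant sets, in the form in which we need them.

\begin{prop}\label{prop:ai}
$(1)$ {\rm (\cite[Theorem 2.8]{SS})} If $U$ is a half-space over $S$ and no translate of $U$ crosses $U$, then $G$ splits over a subgroup commensurable with $S$.

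$(2)$ {\rm (\cite{NSSS})} Finitely many half-spaces can be replaced by half-spaces at finite Hausdorff distance from them, over commensurable subgroups, which are in very good position. This means that if $A$ and $B$ are translates of them which do not cross, then one of $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is empty.
\end{prop}

\section{A criterion for hyperbolicity}\label{sec:hyp}

Poincar\'e duality is not used in this section. A hyperbolic group is {\it locally quasiconvex} if its finitely generated subgroups are quasiconvex. Finitely generated free groups and hyperbolic surface groups have this property.

\begin{prop}\label{prop:hyp}
Let $G$ be a finitely generated torsion-free group acting cocompactly on a CAT$(0)$ cube complex $C$. Suppose that

$(1)$ the stabiliser of each cube is a locally quasiconvex hyperbolic group;

$(2)$ there is an integer $h$ such that no non-trivial element of $G$ stabilises more than $h$ hyperplanes.

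\noindent Then $G$ is hyperbolic and the cube stabilisers are quasiconvex in $G$.
\end{prop}

Distances in $C$ are measured in the $1$-skeleton, and $G_\sigma$ denotes the setwise stabiliser of a cube $\sigma$. The group $G_\sigma\cap G_\tau$ permutes the finitely many hyperplanes which separate $\sigma$ from $\tau$. Hence hypothesis (2) gives
\begin{equation}\label{eq:acyl}
G_\sigma\cap G_\tau\neq\{1\}\quad\Longrightarrow\quad d(\sigma,\tau)\leq h.
\end{equation}

Martin's combination theorem reads as follows (see \cite{Ma1}, and \cite{Ma2} for complexes of groups which are not simple). Let a group act cocompactly and without inversions on a piecewise Euclidean simplicial complex which is CAT(0) and Gromov hyperbolic. Assume that the simplex stabilisers are hyperbolic, that the inclusions between them are quasiconvex, and that the fixed sets of infinite subgroups have uniformly bounded diameter. Then the group is hyperbolic and the simplex stabilisers are quasiconvex in it.

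We apply this to the barycentric subdivision of $C$, whose simplex stabilisers have finite index in cube stabilisers. In view of (1) and \eqref{eq:acyl}, we need only prove that $C$ is hyperbolic.

An {\it $N$-grid} is a copy in $C$ of the square complex $[0,N]^2$ whose $1$-skeleton is isometrically embedded. A finite-dimensional CAT(0) cube complex which is not hyperbolic contains $N$-grids for every $N$ \cite{CDEHV}, \cite{Ge}. Set
$$L=2h+10,\qquad N=2L+h+1.$$
The {\it corners} of an $N$-grid are the subcomplexes $[0,L]^2$ and $[N-L,N]^2$. The next lemma is our substitute for local finiteness.

\begin{lemma}\label{lem:grid}
There is a finite set $K$ of vertices of $C$ such that for each $N$-grid, some translate of $K$ meets both of its corners.
\end{lemma}

\begin{proof}
Suppose not. Exhaust the vertex set of $C$ by finite sets $K_1\subset K_2\subset\cdots$, and choose an $N$-grid $R_m$ for which the conclusion fails with $K=K_m$. For a cell $\sigma$ of $[0,N]^2$, let $\sigma_m$ be the corresponding cell of $R_m$. Fix a non-principal ultrafilter on the indices $m$. Statements about sequences are understood to hold for almost every $m$.

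Choose representatives for the $G$-orbits of cubes. If $\tau_0$ represents the cube $\tau$, put
$$X(\tau)=\{x\in G: x\tau_0=\tau\}.$$
This is a left coset of $G_{\tau_0}$, and we give it the word metric of that group. These spaces are uniformly hyperbolic. Let $\sigma$ be a face of $\tau$. Then $X(\tau)$ lies within a uniformly bounded distance of $X(\sigma)$ in $G$. Moreover $G_\sigma\cap G_\tau$ has finite index in $G_\tau$ and is quasiconvex in $G_\sigma$. Since there are finitely many orbits of such pairs, the resulting maps $X(\tau)\to X(\sigma)$ are uniform quasi-isometric embeddings.

Call two sequences in $G$ equivalent if they are at bounded distance, and call an equivalence class a {\it point}. For a cell $\sigma$ of $[0,N]^2$, let $T_\sigma$ be the set of points represented by a sequence $x_m\in X(\sigma_m)$. Two such sequences are equivalent exactly when they are at bounded distance in $X(\sigma_m)$, because balls in $G$ are finite.

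For $p,q\in T_\sigma$, join representatives by geodesics of $X(\sigma_m)$. The points represented on these geodesics form a linearly ordered set $[p,q]$. By hyperbolicity it does not depend on the choices, and the following hold.
\begin{itemize}
\item If $r\in[p,q]$, then $[p,q]$ is the concatenation of $[p,r]$ and $[r,q]$.
\item Any $p,q,r\in T_\sigma$ have a {\it median}, which lies in $[p,q]\cap[q,r]\cap[r,p]$.
\item If $\sigma$ is a face of $\tau$, then $T_\tau\subset T_\sigma$, and for $p,q\in T_\tau$ the ordered set $[p,q]$ is the same in both.
\end{itemize}

\begin{claim}\label{claim:local}
If $T_\sigma\cap T_\tau$ contains two distinct points, then $d(\sigma,\tau)\leq h$.
\end{claim}

\begin{proof}
Represent the two points by $x_m,y_m\in X(\sigma_m)$. After translating by $x_m^{-1}$, the cosets $X(\sigma_m)$ and $X(\tau_m)$ meet a fixed ball. So they are fixed cosets $X(\sigma')$ and $X(\tau')$, independent of $m$. The unbounded sequence $x_m^{-1}y_m$ lies in $X(\sigma')\cap N_r(X(\tau'))$ for some $r$. This set is a finite union of orbits of $G_{\sigma'}\cap G_{\tau'}$, so that group is infinite. Now apply \eqref{eq:acyl}.
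\end{proof}

Choose $p_s\in T_s$ for each square $s$ of $[0,N]^2$. Let $Z$ be a finite set of points which contains every $p_s$ and, for each interior vertex $v$, a median in $T_v$ of each triple of the four points $p_s$ with $v\in s$. Let $E$ be the $\F_2$-vector space with basis the two-element subsets of $Z$, and define $\partial:E\to\F_2[Z]$ by $\partial\{p,q\}=p+q$.

For $p,q\in Z\cap T_\sigma$, let $c_\sigma(p,q)\in E$ be the sum of the pairs of consecutive points of $Z\cap[p,q]$. Then $\partial c_\sigma(p,q)=p+q$. If $Z$ contains a median of $p,q,r$, then cutting each interval there gives
$$c_\sigma(p,q)+c_\sigma(q,r)+c_\sigma(r,p)=0.$$

For an edge $e$ shared by two squares $s$ and $s'$, put $c_e=c_e(p_s,p_{s'})$. If $v$ is an endpoint of $e$, this equals $c_v(p_s,p_{s'})$. Two applications of the last identity show that the four elements $c_e$ at an interior vertex sum to zero. Hence there is a function $c$ from the squares to $E$ with
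$$c(s)+c(s')=c_e$$
whenever $s$ and $s'$ share the edge $e$.

Fix a basis element $\{p,q\}$. If it occurs in $c_e$, then $p,q\in T_e$. By Claim \ref{claim:local}, the squares adjacent to such edges all lie in a rectangle with sides of length at most $h+4<N$. The squares outside this rectangle form a non-empty set which is connected through shared edges. So the $\{p,q\}$-coordinate of $c(s)$ is constant on them. Let $c_\infty\in E$ have these constants as its coordinates. Then every pair which occurs in $c(s)+c_\infty$ is contained in $T_e$ for some edge $e$ lying with $s$ in a rectangle of sides at most $h+4$.

The element
$$\xi=p_s+\partial\big(c(s)+c_\infty\big)\in\F_2[Z]$$
does not depend on $s$. It has an odd number of terms, so we can choose a point $p$ which occurs in it. For each square $s$, either $p=p_s$ or $p$ belongs to a pair occurring in $c(s)+c_\infty$. Apply this to the squares containing $(0,0)$ and $(N,N)$. We obtain cells $\sigma$ and $\tau$, one in each corner, with $p\in T_\sigma\cap T_\tau$.

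Let $(g_m)$ represent $p$. Then $g_m^{-1}\sigma_m$ and $g_m^{-1}\tau_m$ are independent of $m$. So $g_mK_m$ meets both corners of $R_m$ for some large $m$, contrary to the choice of $R_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]
Let $K$ be given by Lemma \ref{lem:grid}, and let $\mathcal W$ be the finite set of hyperplanes which separate two vertices of $K$. Suppose that $C$ is not hyperbolic. Then it contains an isometrically embedded rectangle $[0,nN]\times[0,N]$ with $n>|\mathcal W|^{h+2}$. Divide this rectangle into $N$-grids $R_1,\dots,R_n$, and choose $g_j$ so that $g_jK$ meets both corners of $R_j$.

Let $P_0,\dots,P_h$ be the hyperplanes dual to the vertical edges between the heights $L$ and $N-L$. They separate the two corners of every $R_j$. Let $Q_j$ be a hyperplane dual to a horizontal edge of $R_j$ which separates its corners. All these hyperplanes are distinct, and
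$$g_j^{-1}(P_0,\dots,P_h,Q_j)\in\mathcal W^{h+2}.$$
Two indices $i\neq j$ give the same tuple. Then $g_jg_i^{-1}$ stabilises $P_0,\dots,P_h$, and it is non-trivial since it sends $Q_i$ to $Q_j$. This contradicts hypothesis (2). Hence $C$ is hyperbolic and Martin's theorem applies.
\end{proof}

\section{The surface theorem}\label{sec:main}

In this section we prove Theorem \ref{th:main}. Let $G$ and $\cF$ be as in its statement.

Choose a half-space $A_i$ over a subgroup commensurable with $F_i$, for each $i$, so that the $A_i$ are in very good position. Let $C$ be the CAT(0) cube complex dual to the translates of the walls $\{A_i,A_i^c\}$ \cite{Sa}. Its hyperplanes correspond to the walls. Two hyperplanes meet exactly when the four intersections of their half-spaces are non-empty. A vertex of $C$ chooses one half-space from each wall, and all but finitely many of the chosen half-spaces contain $1\in G$. Distinct vertices make different choices.

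\begin{lemma}\label{lem:cocompact}
The action of $G$ on $C$ is cocompact. The intersection of two hyperplane stabilisers is finitely generated, and there is an integer $h$ such that no non-trivial element stabilises more than $h$ hyperplanes.
\end{lemma}

\begin{proof}
Relate the wall of $gA_i$ to the vertex $gF_i$ of $\Delta(\cF)$. This relation is $G$-invariant and related objects have commensurable stabilisers. Each object is related to a non-empty finite set of objects of the other kind. Since $G$ is torsion-free, the property of intersecting non-trivially depends only on the commensurability classes of two subgroups. The same is true of finite generation of the intersection.

It follows that two hyperplane stabilisers have finitely generated intersection. It also follows that there are finitely many $G$-orbits of sets of hyperplanes whose stabilisers pairwise intersect non-trivially. In particular these sets have bounded size, which gives $h$.

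Suppose that the stabilisers of two walls $\{A,A^c\}$ and $\{B,B^c\}$ intersect trivially. By Lemma \ref{lem:oneend}, $\partial B\prec A$ or $\partial B\prec A^c$. By Lemma \ref{lem:side}, $B$ does not cross $A$, and by very good position the two hyperplanes are disjoint. Thus there are finitely many orbits of sets of pairwise intersecting hyperplanes. So $C$ is finite-dimensional. As a maximal cube is determined by the hyperplanes through it, the action is cocompact.
\end{proof}

\begin{lemma}\label{lem:FP}
The stabiliser of a cube of positive dimension is a finitely generated free group or a hyperbolic surface group. The stabiliser of a vertex is of type $FP_\infty$.
\end{lemma}

\begin{proof}
The stabiliser of a hyperplane $P$ is a hyperbolic surface group acting cocompactly on the CAT(0) cube complex $P$. The stabilisers of the hyperplanes of $P$ are finitely generated by Lemma \ref{lem:cocompact}, hence quasiconvex. For a cocompact action of a hyperbolic group on a CAT(0) cube complex, quasiconvexity of the hyperplane stabilisers implies that of all cell stabilisers \cite[Theorem A]{GM}. So the stabiliser of each cube of $C$ which meets $P$ is virtually a finitely generated subgroup of a hyperbolic surface group. It is torsion-free, and the first assertion follows.

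Consider the exact sequence of cellular chains
$$0\to C_d(C)\to\cdots\to C_1(C)\to C_0(C)\to\Z\to0.$$
For $i\geq1$, the $\Z G$-module $C_i(C)$ is a finite sum of modules induced from orientation characters of cube stabilisers, so it is of type $FP_\infty$. The module $\Z$ is of type $FP_\infty$ since $G$ is a $PD(3)$ group. If two terms of a short exact sequence are of type $FP_\infty$, so is the third. Hence $C_0(C)$ is of type $FP_\infty$, and so is its summand $\Z[G/G_v]$ for each vertex $v$. Since $\Z G$ is free over $\Z G_v$, this means that $G_v$ is of type $FP_\infty$ (see \cite{Bi}).
\end{proof}

\begin{lemma}\label{lem:vertex}
If a vertex $v$ chooses the half-space $A$, then $G_v\prec A$. In particular $G_v$ has infinite index in $G$ and is not cut by $\cF$.
\end{lemma}

\begin{proof}
There is an $r$ such that every half-space chosen by $v$ is within distance $r$ of $1$. If $g\in G_v$, then $v$ chooses $g^{-1}A$, so $d(g,A)\leq r$. The index is infinite because $A^c\not\prec A$.
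\end{proof}

Theorem \ref{th:main} follows from the next two claims.

\begin{claim}\label{claim:split}
If some vertex stabiliser is not free, then $G$ splits over a surface group which is not cut by $\cF$.
\end{claim}

\begin{proof}
Suppose that $V=G_v$ is not free. By the theorems of Grushko and Stallings, it has a one-ended free factor $H$. This is a retract of $V$, so it is of type $FP_\infty$, and it has infinite index in $G$. Let $S\leq H$ and $U$ be given by Lemma \ref{lem:peripheral}. We show that for every $g\in G$,
\begin{equation}\label{eq:oneside}
gH\prec U\quad\text{or}\quad gH\prec U^c.
\end{equation}

If $g\in H$, then $gH\subset U^c$.

If $g\in V\setminus H$, then $S\cap gHg^{-1}=\{1\}$, because a free factor is malnormal. So Lemma \ref{lem:oneend} applies.

If $g\notin V$, there is a half-space $A$ such that $v$ chooses $A^c$ and $gv$ chooses $A$. By Lemma \ref{lem:vertex}, $V\prec A^c$ and $gV\prec A$. Since $\partial U\prec S\prec A^c$, Lemma \ref{lem:side} shows that $A\prec U$ or $A\prec U^c$. As $gH\prec A$, this proves \eqref{eq:oneside}.

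Now $\partial(gU)\prec gH$. So \eqref{eq:oneside} and Lemma \ref{lem:side}, applied to the half-space $U^c$ or $U$, show that $gU$ does not cross $U$. By Proposition \ref{prop:ai}(1), $G$ splits over a subgroup commensurable with $S$. This subgroup is a surface group, and it is not cut by $\cF$ because $S\leq V$.
\end{proof}

\begin{claim}\label{claim:kleinian}
If every vertex stabiliser is free, then $G$ is the fundamental group of a closed hyperbolic $3$-manifold.
\end{claim}

\begin{proof}
By Lemma \ref{lem:FP}, every cube stabiliser is a finitely generated free group or a hyperbolic surface group. By Lemma \ref{lem:cocompact} and Proposition \ref{prop:hyp}, $G$ is hyperbolic and the cube stabilisers are quasiconvex. The boundary of $G$ is a $2$-sphere \cite{BM}.

We could now appeal to \cite{OAI}, but earlier results suffice. A hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilisers is virtually special \cite[Theorem D]{GM}. Hence a finite index subgroup of $G$ acts properly and cocompactly on a CAT(0) cube complex. A hyperbolic group with such an action and with boundary $S^2$ is virtually a cocompact Kleinian group \cite{Ha}. By Mostow rigidity, $G$ acts properly and cocompactly on $\mathbb H^3$. The action is free since $G$ is torsion-free.
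\end{proof}

To deduce the corollaries we need a standard fact. For quasiconvex subgroups of hyperbolic groups it goes back to \cite{GMRS} and \cite{Sa2}.

\begin{lemma}\label{lem:morse}
A finite family of Morse surface subgroups of negative Euler characteristic has finite intersection type.
\end{lemma}

\begin{proof}
Morse subgroups are finitely generated and undistorted. The intersection of two of them is Morse, and they have finite width \cite{AMST}, \cite{Tr}. This gives the first condition and bounds the size of a complete subgraph of $\Delta(\cF)$.

As the $F_i$ are hyperbolic, geodesics of $G$ with both endpoints within a fixed distance of a coset $gF_i$ are uniformly Morse. We use two properties of such geodesics \cite[\S2]{Co}. Triangles formed by them are uniformly slim. Two of them which are long compared with the distances between their endpoints come uniformly close.

Let $t\neq1$ stabilise two cosets $P$ and $P'$, and pick $x\in P$ and $y\in P'$. The second property, applied to $[x,t^nx]$ and $[y,t^ny]$ with $n$ large, bounds $d(P,P')$ uniformly. By the first, there is a $D$ such that any three pairwise adjacent cosets $P,P',P''$ satisfy $P\cap N_D(P')\cap N_D(P'')\neq\emptyset$.

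Let $P_0,\dots,P_n$ span a complete subgraph. The sets $P_0\cap N_D(P_j)$ are uniformly quasiconvex in the hyperbolic space $P_0$, and they intersect pairwise. As $n$ is bounded, some point of $P_0$ is uniformly close to all of them. Only finitely many cosets meet a given ball of $G$, so there are finitely many orbits of complete subgraphs.
\end{proof}

Corollary \ref{cor:morse} is immediate from Lemma \ref{lem:morse} and Theorem \ref{th:main}.

\begin{proof}[Proof of Corollary \ref{cor:char}]
The conditions are sufficient by Theorem \ref{th:main} and the torus theorem.

Conversely, let $G$ be the group of a closed hyperbolic $3$-manifold. By \cite{KM} and \cite{BW}, there is a finite family $\cF$ of quasi-Fuchsian subgroups such that any two points of $\partial\mathbb H^3$ are separated by a translate of one of their limit circles. Applying this to the fixed points of a non-trivial element, we see that $\cF$ cuts every non-trivial subgroup. By Lemma \ref{lem:morse}, $\cF$ and each of its members have finite intersection type. This proves (1).

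For (2), a $PD(3)$ group which is a $3$-manifold group is the group of a closed aspherical $3$-manifold. By geometrisation, this manifold is hyperbolic unless its group contains $\Z^2$.
\end{proof}

\section{Almost coherence}\label{sec:coherence}

In this section we prove Theorem \ref{th:coherent}. The proof is a homological version of Scott's construction of compact cores \cite{Sc}.

Let $H$ be a finitely generated left-orderable subgroup of a $PD(3)$ group $G$. Passing to subgroups of index at most $2$, we may assume that $G$ is orientable. We may also assume that $H$ has infinite index and, by the theorems of Grushko and Stallings, that it is one-ended.

Orderability is used only through Linnell's theorem \cite{Li}: a non-zero element of $\Z H$ acts injectively on $\ell^2(H)$, so its von Neumann rank is $1$. Any positive lower bound for these ranks would serve equally well. The use of such a bound to obtain finiteness properties goes back to \cite{KLL}; see also \cite{JL}.

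Attach finitely many $G$-orbits of $2$-cells to the Cayley graph to obtain a complex $X$ with $H_1(X)=0$. For $Y\subset G$, let $X[Y]$ be the union of the cells all of whose vertices lie in $Y$. Chains and cochains have integer coefficients. We need one instance of the coarse Alexander duality of \cite{KK1}, and we include its proof.

\begin{lemma}\label{lem:duality}
There is a constant $D$ with the following property. Let $Y\subset Y'\subset G$. Suppose that each finitely supported $1$-cocycle on $X[Y']$ agrees on $X[Y]$ with the coboundary of a finitely supported function. Then each $1$-cycle in $X[G\setminus N_D(Y')]$ bounds in $X[N_D(G\setminus Y)]$.
\end{lemma}

\begin{proof}
Extend the chain complex of $X$ to a resolution $C_*$ of $\Z$ by finitely generated free $\Z G$-modules. Let $C^*_c$ be the complex of finitely supported cochains. Since $G$ is an orientable $PD(3)$ group,
$$0\to C^0_c\to C^1_c\to C^2_c\to Z^3_c\to\Z\to0$$
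is a projective resolution of $\Z$. Let $\alpha$ be a chain equivalence from $C_*$ to this resolution and $\beta$ a homotopy inverse, with $\beta\alpha-1=\partial s+s\partial$. The maps $\alpha:C_1\to C^2_c$, $\beta:C^1_c\to C_2$ and $s:C_1\to C_2$ are equivariant maps of finitely generated free modules. So there is a $D$ such that all vertices in the image of a cell are within distance $D$ of each vertex of that cell.

Let $\gamma$ be a $1$-cycle in $X[G\setminus N_D(Y')]$. Then $\alpha\gamma$ is a $2$-cocycle which vanishes on $X[Y']$. Write $\alpha\gamma=\delta u$ with $u\in C^1_c$. The cochain $u$ is a cocycle on $X[Y']$, so after subtracting a coboundary we may assume that it vanishes on $X[Y]$. Then $\gamma=\partial(\beta u-s\gamma)$, and $\beta u-s\gamma$ lies in $X[N_D(G\setminus Y)]$.
\end{proof}

Fix $a>D$ so that $X[N_{a-D}(H)]$ is connected. We apply Lemma \ref{lem:duality} twice, first to neighbourhoods of $H$ and then to their complements.

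\begin{claim}\label{claim:inner}
There is a $b\geq a+D$ such that the hypothesis of Lemma \ref{lem:duality} holds for $Y=N_{a+D}(H)$ and $Y'=N_b(H)$.
\end{claim}

\begin{proof}
It suffices to find $b$ such that every finitely supported $1$-cocycle $z$ on $X[N_b(H)]$ vanishes on the $1$-cycles of $X[Y]$. Indeed, $z$ is then equal on $X[Y]$ to $\delta f$ for some function $f$. Since $X[Y]$ is one-ended, $f$ is constant outside a finite set.

Suppose that there is no such $b$. Each $1$-cycle bounds in some $X[N_b(H)]$, together with all its $H$-translates. So we can choose inductively finitely supported cochains $z_j$ and cycles $\rho_j$ on $X[Y]$ such that
$$z_j(\rho_j)\neq0,\qquad z_j(g\rho_i)=0\quad\text{for all } g\in H \text{ and } i<j.$$
The formula $\hat z_j(\rho)=\sum_{g\in H}z_j(g^{-1}\rho)\,g$ defines a $\Z H$-linear map from $C_1(X[Y])\cong(\Z H)^e$ to $\Z H$, where $e$ is the number of orbits of edges. Hence the matrix $\big(\hat z_j(\rho_i)\big)_{i,j\leq n}$ is the product of an $n\times e$ and an $e\times n$ matrix, and its von Neumann rank is at most $e$. It is also triangular with non-zero diagonal entries, so its rank is $n$. This is impossible for $n>e$.
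\end{proof}

Put $O_0=G\setminus N_a(H)$ and $O_1=G\setminus N_{b+D}(H)$. By Lemma \ref{lem:duality},
\begin{equation}\label{eq:outer}
\text{every $1$-cycle of $X[O_1]$ bounds in $X[O_0]$.}
\end{equation}

\begin{claim}\label{claim:outer}
There is a set $O_2\subset O_1$ with $H$-finite complement in $G$ and with the following property. If $f:O_1\to\Z$ has finitely supported coboundary, then on $X[O_2]$ it is the sum of a locally constant function and a finitely supported function.
\end{claim}

\begin{proof}
Let $U$ be a component of $X[O_1]$ and $K$ its stabiliser in $H$. Then $K$ acts freely, with finitely many orbits, on the set of edges leaving $U$. Call two of these edges adjacent if they lie on a common $2$-cell. The resulting graph is connected. For otherwise one of its components would define a $1$-cocycle of $X$ modulo $2$. Since $U$ and its complement are connected, this cocycle would be non-zero on some loop, whereas $H_1(X)=0$. It follows that $K$ is finitely generated.

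Call a set of vertices of $U$ a {\it cut} if only finitely many edges of $U$ leave it. Fix a vertex $u$ of $U$ adjacent to the complement of $U$. Suppose that a cut contains only finitely many points of $Ku$. Then it contains only finitely many of the vertices adjacent to the complement of $U$, since these are within bounded distance of $Ku$ in $U$. So it has finite boundary in $X$, and it is finite because $G$ is one-ended. Thus a cut is determined, up to a finite set, by its intersection with $Ku$ up to a finite set.

By \cite[Theorem II.2.20]{DD}, the Boolean ring of cuts is generated by an increasing union of nested $K$-invariant families $\mathcal E_n$, each of which is the edge set of a tree $T_n$. Under this identification, the intersection of a cut with $Ku$ corresponds to the set of $k\in K$ for which $kw$ lies on a given side of the edge, where $w$ is a fixed vertex of $T_n$. The group $K$ is torsion-free, so it acts on $T_n$ with trivial edge stabilisers and no inversions.

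An edge outside a minimal invariant subtree therefore gives a finite or cofinite cut. Two edges of that subtree which meet at a vertex of valence $2$ in it give the same cut, up to finite sets and complementation. By Grushko's theorem, the number of remaining orbits is bounded in terms of the rank of $K$, independently of $n$. Hence there are finitely many cuts whose $K$-translates generate all cuts modulo finite sets.

There are finitely many $H$-orbits of components $U$. Choose such generating cuts for one component in each orbit. Let $O_2$ be obtained from $O_1$ by deleting all $H$-translates of the endpoints of the edges which leave these cuts. The claim then holds for the characteristic function of any cut. A function $f$ as in the statement is non-constant on only finitely many components, and on each of these it is an integer combination of finitely many such characteristic functions.
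\end{proof}

\begin{proof}[Proof of Theorem \ref{th:coherent}]
By \eqref{eq:outer}, a finitely supported $1$-cocycle on $X[O_0]$ is the coboundary of a function on $X[O_1]$. By Claim \ref{claim:outer}, the hypothesis of Lemma \ref{lem:duality} holds for $Y=O_2$ and $Y'=O_0$. Hence there is a $c\geq a$ such that every $1$-cycle of $X[N_{a-D}(H)]$ bounds in $X[N_c(H)]$.

Let $\Gamma\subset\Gamma'$ be the $1$-skeleta of these two complexes. As $\Gamma$ is connected and $H$ acts freely, there is an $H$-equivariant retraction $\Gamma'\to\Gamma$. It maps the finitely generated $\Z H$-module of $1$-boundaries of $X[N_c(H)]$ onto $H_1(\Gamma)$. So $H$ acts freely and cocompactly on a connected graph whose first homology is a finitely generated $\Z H$-module. This means that $H$ is of type $FP_2$.
\end{proof}

\end{document}
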